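# The control cost of the heat equation with a real potential: Landis' exponent in the plane, Meshkov's exponent in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known bound on the cost of controlling $\dot w-\Delta w+Vw=0$ from an equidistributed set grows like $\exp(C\|V\|_\infty^{2/3})$. We show that for real potentials the correct exponent depends on the dimension. In the plane, $2/3$ can be lowered to $3/5$ for every real $V$, and to the optimal value $1/2$ if $-\Delta+V\ge0$, in both cases up to logarithms. In every dimension $d\ge3$ the exponent $2/3$ is attained, even by non-negative potentials. The planar bounds follow from new spectral inequalities. These rest on a Carleman estimate for vector-valued generalized analytic functions, with a weight that depends on the function. We also draw consequences for de-homogenization.

## 1 Introduction

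The problem behind this paper is the following. Let $\Omega$ be $\mathbb R^d$ or a torus $\mathbb R^d/(L\mathbb Z)^d$. Let $V\in L^\infty(\Omega)$ be real-valued, and put $H=-\Delta+V$ and $\kappa=\min\sigma(H)$. Consider the system
$$\dot w+Hw=\mathbf 1_S\,v,\qquad w(0)=w_0\in L^2(\Omega).$$
Its *control cost* $C_T$ is the smallest number such that every $w_0$ can be steered to zero in time $T$ by a control of $L^2$-norm at most $C_T\|w_0\|$. By duality, $C_T$ is the best constant in
$$\|e^{-TH}\phi\|^2\le C_T^2\int_0^T\|e^{-tH}\phi\|_{L^2(S)}^2\,dt,\qquad \phi\in L^2(\Omega).\tag{1.1}$$

We assume throughout that $S$ is *$(G,\delta)$-equidistributed*, with $0<\delta<G/2$. This means that each cell $j+(-G/2,G/2)^d$, $j\in(G\mathbb Z)^d$, contains a ball $B(z_j,\delta)\subset S$. On the torus we assume $L\in G\mathbb N$ and identify sets and functions with periodic ones.

Nakić, Täufer, Tautenhahn and Veselić [NTTV] estimated $C_T$ in this setting, uniformly in $\Omega$. Their bound depends on the potential through $\|V\|_\infty^{2/3}$. The same power appears in the Carleman estimates of Fernández-Cara and Zuazua [FZ] and of Bourgain and Kenig [BK]. It is described in [NTTV, Remark 4.14] as optimal in even dimensions, by reference to Duyckaerts, Zhang and Zuazua [DZZ]. However, the examples in [DZZ] are built from Meshkov's solutions [Me] and need complex or matrix-valued potentials. For real potentials, tunnelling suggests the power $1/2$, which is also the power in Landis' conjecture.

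Fix $\Omega,T,G,\delta$. Let $\mathcal C(M)$ be the supremum of $\ln C_T$ over all $(G,\delta)$-equidistributed $S$ and all real $V$ with $\|V\|_\infty\le M$. Let $\mathcal C^+(M)$ be the same supremum under the additional condition $H\ge0$.

**Theorem 1.1.** *There are $c,C>0$, independent of the size of $\Omega$, such that for all large $M$:*

1. *If $d=2$, then $\;cM^{1/2}\le\mathcal C^+(M)\le CM^{1/2}\ln^2M$.*
2. *If $d=2$, then $\;\mathcal C(M)\le CM^{3/5}\ln^{6/5}M$.*
3. *If $d\ge3$, then $\;cM^{2/3}\le\mathcal C^+(M)\le\mathcal C(M)\le CM^{2/3}$.*

The upper bound in part 3 is that of [NTTV]. For $d=1$ the exponent is known to be $1/2$, see Zhu and Zhuge [ZZ]. Thus the exponent is now determined for non-negative operators in every dimension, and for all real potentials in every dimension except two. In the plane, without a sign condition, we show only that it lies in $[1/2,3/5]$. We also do not know whether the logarithms are needed.

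For a *single* real solution of $\Delta u=Vu$ in the plane, the power $1/2$ is known. It is due to Kenig, Silvestre and Wang [KSW] for $V\ge0$, and to Logunov, Malinnikova, Nadirashvili and Nazarov [LMNN] in general, up to a logarithm. See [LS] for equations with drift and [EL] for elliptic control problems. These proofs use the quotient $\bar f/f$ of a scalar function, or the nodal set of the solution. They do not apply to sums of eigenfunctions, which is what the heat equation requires. Recent work on (1.1) treats Lipschitz potentials [ZZ], unbounded potentials [LT] and measurable control sets [WZ]. To our knowledge, $2/3$ has not previously been lowered for general bounded real potentials in any dimension $d\ge2$.

Our approach is as follows. If $u$ lies in a spectral subspace, then a suitably normalized vector $U=(u,Hu,H^2u,\dots)$ solves $HU=\Lambda U$ with a constant matrix $\Lambda$. We therefore need an estimate for vectors which still detects that $V$ is real and scalar. We obtain it from the logarithm of the Lie norm on $\mathbb C^n$. This is a classical plurisubharmonic function whose Levi form at $f$ annihilates both $f$ and $\bar f$.

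The examples for $d\ge3$ follow Meshkov's scheme, combined with the switching between transversal directions that goes back to Pliś [Pl]. Real solutions with Meshkov's decay were constructed on cylinders by Filonov and Krymskii [FK]. We also recall a 2026 preprint of Frank and Ivanisvili on $\mathbb R^d$, $d\ge3$. We claim no priority for that phenomenon. What we need is a periodic, non-negative potential together with a low eigenvalue, and we give a complete construction.

Section 2 states the Carleman estimate and a Hautus test, and Section 3 proves them. Section 4 contains the spectral inequalities, the cost estimates and the lower bounds. Section 5 concerns de-homogenization.

## 2 A Carleman estimate and a Hautus test in the plane

In Sections 2 and 3 we take $d=2$ and $G=1$. We identify $\mathbb R^2$ with $\mathbb C$ and write $\partial=\frac12(\partial_1-i\partial_2)$, so that $\Delta=4\partial\bar\partial$. Constants depend at most on $\delta$. In particular they never depend on the number $n$ of components. For $\tau>0$ put
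$$\mathcal R=\{\delta/4<|x|<5\},\qquad \varphi(x)=\tau/|x|.$$

**Theorem 2.1.** *Let $m\ge e$ and $0<\tau\le m^2$. Let $a,b\colon\mathcal R\to\mathbb C$ be measurable with $|a|,|b|\le m$, and let $f\in W^{1,4}(\mathcal R;\mathbb C^n)$ have compact support. Then there is a smooth real function $s$ on $\mathcal R$, depending on $f$, such that*
$$|s|\le Cm,\qquad|\nabla s|\le Cm\ln m,\qquad|\nabla^2s|\le Cm^2,\tag{2.1}$$
*and*
$$\|e^{\varphi+s}f\|\le C\,\frac m\tau\,\bigl\|e^{\varphi+s}(\bar\partial f-af-b\bar f)\bigr\|.\tag{2.2}$$

Here $\bar f$ is the componentwise conjugate.

**Remark 2.2.** Treating $b\bar f$ as an error in the usual Carleman estimate for $\bar\partial$ requires $\tau\gtrsim m^2$. Theorem 2.1 covers the opposite range. For $n=1$ one can write $b\bar f=(b\bar f/f)f$, which is the similarity principle of Bers and Vekua [Ve]. For $n\ge2$ the vector $\bar f$ is in general not a multiple of $f$.

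Let $S'=\bigcup_jB(z_j,\delta/2)$.

**Theorem 2.3.** *There are $k_0$ and $C$ with the following property. Let $k\ge k_0$ and $\|V\|_\infty\le k^2$, and let $\Lambda$ be a real $n\times n$ matrix with $\|\Lambda\|\le k^2$. Suppose that either*

- (a) *$H\ge0$ and $\tau_*=k\ln k+\sqrt{k\|\Lambda\|}$, or*
- (b) *$\tau_*=k^{6/5}\ln^{1/5}k$.*

*Then every $U\in H^2(\Omega;\mathbb R^n)\cap W^{2,4}_{\rm loc}$ satisfies*
$$\|U\|\le e^{C\tau_*}\bigl(\|U\|_{L^2(S')}+\|(H-\Lambda)U\|\bigr).$$

The operator $H$ acts on each component. The matrix $\Lambda$ need not be symmetric, and in our application it is nilpotent. Both theorems are proved in the next section.

## 3 Proofs of Theorems 2.1 and 2.3

For $f,v\in\mathbb C^n$ write $f\cdot v=\sum_jf_jv_j$. Fix $\epsilon\in(0,1]$ and put $r^2=1-\epsilon^2$. For $f\ne0$ define
$$N=|f|^2,\qquad Q=f\cdot f,\qquad R=\sqrt{N^2-r^2|Q|^2},\qquad\Psi(f)=\ln(N+R).$$
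Since $\epsilon N\le R\le N$, the function $\Psi$ is smooth. For $\epsilon=0$, the quantity $N+R$ would be the square of the Lie norm. At the point $f$ set
$$\Psi'(v)=\sum_j\frac{\partial\Psi}{\partial f_j}v_j,\qquad\mathcal L(v)=\sum_{i,j}\frac{\partial^2\Psi}{\partial f_i\partial\bar f_j}v_i\bar v_j .$$

**Lemma 3.1.** *For all $v\in\mathbb C^n$ and $c\in\mathbb C$,*
$$|\Psi'(v)|^2\le\frac{2|v|^2}N,\qquad0\le\mathcal L(v)\le\frac{|v|^2}{\epsilon N},\qquad\mathcal L(v+cf)=\mathcal L(v),\qquad\mathcal L(\bar f)\le\epsilon .$$

*Proof.* Differentiation gives
$$\frac{\partial\Psi}{\partial f}=\frac1R\Bigl(\bar f-\frac{r^2\bar Q}{N+R}f\Bigr).$$
Using $r^2|Q|^2=N^2-R^2$, the squared length of the vector in brackets is at most
$$N-2(N-R)+N\frac{N-R}{N+R}=\frac{2R^2}{N+R}.$$
This proves the first bound.

Since $\Psi(cf)=\Psi(f)+\ln|c|^2$, we have $\Psi'(f)=1$. Differentiating this identity with respect to $\bar f_j$ shows that $f$ lies in the kernel of the Hermitian form $\mathcal L$. So it suffices to consider $v$ with $v\cdot\bar f=0$.

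Put $\beta=f\cdot v$ and differentiate along $\zeta\mapsto f+\zeta v$ at $\zeta=0$. We find $\partial_\zeta N=0$ and $\partial_\zeta\bar\partial_\zeta N=|v|^2$, as well as
$$\partial_\zeta R=-\frac{r^2\bar Q\beta}R,\qquad\partial_\zeta\bar\partial_\zeta R=\frac{N|v|^2-2r^2|\beta|^2-|\partial_\zeta R|^2}R .$$
Consequently
$$\mathcal L(v)=\frac{|v|^2}R-\frac{r^2|\beta|^2}{N+R}\Bigl(\frac2R+\frac{N^2-R^2}{R^3}+\frac{N-R}{R^2}\Bigr)=\frac{|v|^2}R-\frac{r^2N|\beta|^2}{R^3}.$$
In particular $\mathcal L(v)\le|v|^2/(\epsilon N)$.

Let $v_0=\bar f-(\bar Q/N)f$ be the component of $\bar f$ orthogonal to $f$. Then $N|v_0|^2=N^2-|Q|^2\le R^2$. Moreover $|\beta|\le|v||v_0|$, with equality for $v=v_0$. Since $R^2-r^2N|v_0|^2=\epsilon^2N^2$, we obtain
$$\mathcal L(v)\ge\epsilon^2N^2|v|^2/R^3\ge0,$$
again with equality in the first inequality for $v=v_0$. Hence $\mathcal L(\bar f)=\mathcal L(v_0)\le\epsilon^2N/R\le\epsilon$. ∎

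*Proof of Theorem 2.1.* Put $h=\bar\partial f-af-b\bar f$ and $\epsilon=\tau/(1000m^2)$. The function $f$ is continuous, so the set $O=\{f\ne0\}$ is open. On $O$ we have, in the sense of distributions,
$$\partial\bar\partial\,\Psi(f)=2\operatorname{Re}\partial\bigl[\Psi'(\bar\partial f)\bigr]+\mathcal L(\partial f)-\mathcal L(\bar\partial f).\tag{3.1}$$
For smooth $f$ this follows from the chain rule. The general case follows by mollification, since $f\in C^0\cap W^{1,2}$.

Split $\Psi'(\bar\partial f)=p+p_1$, where $p=\Psi'(af+b\bar f)$ and $p_1=\Psi'(h)$. By Lemma 3.1,
$$|p|\le3m,\qquad|p_1|^2\le\frac{2|h|^2}N,\qquad\mathcal L(\bar\partial f)=\mathcal L(b\bar f+h)\le2\epsilon m^2+\frac{2|h|^2}{\epsilon N}.$$
Extend $p$ by zero and let $\varsigma=\frac1{\pi z}*p$. Then $\varsigma$ is continuous, belongs to $W^{1,2}_{\rm loc}$, and satisfies $\bar\partial\varsigma=p$. Define
$$\Theta=\Psi(f)-2\operatorname{Re}\varsigma+2\varphi\qquad\text{on }O.$$
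On $\mathcal R$ we have $\Delta\varphi=\tau/|x|^3\ge\tau/125$. Therefore (3.1) and $\mathcal L(\partial f)\ge0$ give
$$\partial\bar\partial\Theta\ge2\operatorname{Re}\partial p_1+\frac\tau{500}-\frac{2|h|^2}{\epsilon N}\qquad\text{on }O.$$

For $\eta>0$ we test this inequality with $(e^\Theta-\eta)_+$, which has compact support in $O$. This yields
$$\int(e^\Theta-\eta)_+\Bigl(\frac\tau{500}-\frac{2|h|^2}{\epsilon N}\Bigr)\le\int_{\{e^\Theta>\eta\}}e^\Theta\bigl(2\operatorname{Re}(p_1\partial\Theta)-|\partial\Theta|^2\bigr)\le\int_Oe^\Theta|p_1|^2 .$$
Let $\eta\to0$. Since $e^\Theta=(N+R)\,e^{2\varphi-2\operatorname{Re}\varsigma}$ and $N\le N+R\le2N$, we arrive at
$$\|e^{\varphi-\operatorname{Re}\varsigma}f\|^2\le\frac C{\epsilon\tau}\,\|e^{\varphi-\operatorname{Re}\varsigma}h\|^2 .$$
This is (2.2) with $-\operatorname{Re}\varsigma$ in place of $s$.

It remains to smooth the weight. Let $K(z)=(1-\chi_0(mz))/(\pi z)$, where $\chi_0\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. Put $s=-\operatorname{Re}(K*p)$. Then $\|K-\frac1{\pi z}\|_{L^1}\le C/m$, so that $|s+\operatorname{Re}\varsigma|\le C$. The $L^1(B(0,10))$-norms of $K$, $\nabla K$ and $\nabla^2K$ are at most $C$, $C\ln m$ and $Cm$, respectively. This gives (2.1). ∎

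For the next lemma put
$$X=\nabla\varphi,\qquad\mathcal AW=X\cdot\nabla W+|X|^2W .$$
On $\mathcal R$ we have $\tau/25\le|X|\le C\tau$ and $|\nabla X|\le C\tau$. Given $s$, we write $\psi=\varphi+s$ and $\|\cdot\|_\psi=\|e^\psi\cdot\|$.

**Lemma 3.2.** *There is $C_1$ such that the following holds. If $s$ satisfies (2.1) and $C_1m\ln m\le\tau\le m^2$, then every $W\in H^2(\mathcal R;\mathbb R^n)$ with compact support satisfies*
$$\tau\|W\|_\psi\le C\|\nabla W\|_\psi,\tag{3.2}$$
$$\|\mathcal AW\|_\psi\le C\bigl(\|\Delta W\|_\psi+\tau m\ln m\,\|W\|_\psi\bigr).\tag{3.3}$$

*Proof.* For large $C_1$ we have $|\nabla s|\le\tau/100$ and $\tau\ge20$. Hence $\operatorname{div}(e^{2\psi}x)\le-\frac\tau5e^{2\psi}$. Multiplying by $|W|^2$ and integrating by parts gives (3.2).

For (3.3) let $v=e^\psi W$, and denote the bracket on the right of (3.3) by $J$. We have
$$e^\psi\Delta W=\Delta v-2\nabla\psi\cdot\nabla v+(|\nabla\psi|^2-\Delta\psi)v .$$
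Testing with $v$ gives $\|\nabla v\|\le C(\tau\|v\|+\tau^{-1}\|\Delta W\|_\psi)$. Together with (2.1), this shows that
$$Z=\Delta v+|X|^2v-2X\cdot\nabla v$$
satisfies $\|Z\|\le CJ$. Next, integration by parts gives
$$\bigl|\langle\Delta v+|X|^2v,\;X\cdot\nabla v\rangle\bigr|\le C\bigl(\tau\|\nabla v\|^2+\tau^3\|v\|^2\bigr)\le CJ^2,$$
where we used $\tau\le m^2$. Pairing $Z$ with $X\cdot\nabla v$, we conclude that $\|X\cdot\nabla v\|\le CJ$. Finally, $e^\psi\mathcal AW=X\cdot\nabla v-(X\cdot\nabla s)v$, and (3.3) follows. ∎

*Proof of Theorem 2.3.* Let $\tau=C_2\tau_*$. We choose first $C_2$ and then $k_0$ large. Until the last step, the constants $C$ do not depend on $C_2$.

Fix a cell and move its point $z_j$ to the origin. Put $F=(H-\Lambda)U$, so that
$$(\Delta-V)U=-\Lambda U-F .$$
Let $\chi\in C_c^\infty(\mathcal R)$ take values in $[0,1]$ and equal $1$ for $\delta/3\le|x|\le4$. Set
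$$\Xi=\mathbf 1_{\mathcal R}|F|+\mathbf 1_{\operatorname{supp}\nabla\chi}\,(|U|+|\nabla U|).$$
In each case we shall find $m\ge e$ with $C_1m\ln m\le\tau\le m^2$ such that
$$\|e^\varphi\chi U\|\le e^{Cm}\|e^\varphi\Xi\|.\tag{3.4}$$

*Case (a).* Since $H\ge0$, there is a positive solution $\phi$ of $\Delta\phi=V\phi$ on $\mathbb R^2$; this is the Allegretto–Piepenbrink theorem [Si, Theorem C.8.1]. On the torus, note that the periodic extension of $H$ to $\mathbb R^2$ is again non-negative. Harnack's inequality and the interior gradient estimate on discs of radius $1/k$ show that $\sigma=\ln\phi$ satisfies $|\nabla\sigma|\le Ck$. The use of such a multiplier is taken from [KSW].

Put $W=\chi U$ and $f=\partial W-W\partial\sigma$. Since $W$ is real and $\Delta\sigma+|\nabla\sigma|^2=V$, we have
$$\bar\partial f+(\partial\sigma)\bar f=\tfrac14(\Delta-V)W,\qquad|(\Delta-V)W|\le\|\Lambda\||W|+C\,\Xi .$$
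Apply Theorem 2.1 with $m=Ck$. The conditions on $m$ and $\tau$ hold for large $C_2$ and $k_0$. We have $|\nabla W|\le2|f|+Ck|W|$, so (3.2) gives $\tau\|W\|_\psi\le C\|f\|_\psi$. Hence
$$\|W\|_\psi\le\frac{Ck}{\tau^2}\bigl(\|\Lambda\|\,\|W\|_\psi+\|\Xi\|_\psi\bigr).$$
Since $\tau^2\ge C_2^2k\|\Lambda\|$, the first term on the right can be absorbed. With $|s|\le Cm$ we obtain (3.4).

*Case (b).* Put $m=7k^2/\tau$. The conditions on $m$ and $\tau$ hold for large $k_0$.

We first remove the leading part of $\Lambda$ by a change of gauge. Let $g=|x|^3/(6\tau)$, so that $2\nabla g=-X/|X|^2$. For $Y=e^{g\Lambda}U$ we compute
$$(\Delta-V)Y=\Lambda(2\nabla g\cdot\nabla Y-Y)+\bigl((\Delta g)\Lambda-|\nabla g|^2\Lambda^2\bigr)Y-e^{g\Lambda}F .$$
The first bracket equals $-\mathcal AY/|X|^2$, and $\|e^{\pm g\Lambda}\|\le e^{Cm}$ on $\mathcal R$. Therefore $W=\chi Y$ satisfies
$$|(\Delta-V)W|\le C\Bigl(\frac m\tau|\mathcal AW|+m^2|W|\Bigr)+e^{Cm}\Xi .\tag{3.5}$$

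Let $f=\partial W$ and $\mathbf X=X_1+iX_2$. Since $W$ is real, $X\cdot\nabla W=\mathbf Xf+\overline{\mathbf Xf}$. Thus
$$W=|X|^{-2}\bigl(\mathcal AW-\mathbf Xf-\overline{\mathbf Xf}\bigr).$$
Substituting this into the term $VW$ of $4\bar\partial f=VW+(\Delta-V)W$ gives
$$\bar\partial f=af+\bar a\bar f+h,\qquad a=-\frac{V\mathbf X}{4|X|^2},\qquad4h=(\Delta-V)W+\frac{V}{|X|^2}\mathcal AW .$$
Here $|a|\le m$, and $|h|$ obeys a bound of the form (3.5). Let $s$ be the function given by Theorem 2.1.

We have $|VW|\le\tau m|W|$. We insert this and (3.5) into (3.3) and absorb the term $\frac m\tau\|\mathcal AW\|_\psi$. This gives
$$\|\mathcal AW\|_\psi\le C\tau m\ln m\,\|W\|_\psi+e^{Cm}\|\Xi\|_\psi ,$$
and hence
$$\|h\|_\psi\le Cm^2\ln m\,\|W\|_\psi+e^{Cm}\|\Xi\|_\psi .$$
By (3.2) and (2.2),
$$\|W\|_\psi\le\frac{Cm}{\tau^2}\|h\|_\psi\le\frac{Cm^3\ln m}{\tau^2}\|W\|_\psi+e^{Cm}\|\Xi\|_\psi .$$
Now $m^3\ln m/\tau^2\le Ck^6\ln k/\tau^5=C\,C_2^{-5}$. For large $C_2$ we can absorb the first term, and (3.4) follows.

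*Conclusion.* We have $\varphi\ge\tau/2$ for $|x|\le2$, and $\varphi\le\tau/4$ for $|x|\ge4$. On all of $\mathcal R$ we have $\varphi\le4\tau/\delta$. Since $|\Delta U|\le2k^2|U|+|F|$, Caccioppoli's inequality bounds $\nabla U$ on a disc by $C(k\|U\|+\|F\|)$, with norms taken on a larger disc. Moreover $m/\tau\to0$ as $k\to\infty$. For large $k_0$, inequality (3.4) therefore implies
$$\|U\|_{L^2(B(z_j,2))}\le e^{C\tau}\bigl(\|U\|_{L^2(B(z_j,\delta/2))}+\|F\|_{L^2(B(z_j,6))}\bigr)+e^{-\tau/8}\|U\|_{L^2(B(z_j,6))}.$$
The discs $B(z_j,2)$ cover $\Omega$, and the discs $B(z_j,6)$ have bounded overlap. We square, sum over the cells, and absorb the last term. ∎

## 4 Spectral inequalities and bounds on the control cost

Let $P_H(\lambda)$ be the spectral projector of $H$ for $(-\infty,\lambda]$. We use the dimensionless quantities
$$k=e+G\|V-\kappa\|_\infty^{1/2},\qquad E=G^2(\lambda-\kappa).$$
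Note that $\|V-\kappa\|_\infty\le2\|V\|_\infty$. Constants now depend only on $d$ and $\delta/G$.

We quote two results from [NTTV]. The first is Theorem 4.3 there: in every dimension,
$$\|u\|\le\exp\bigl(C(k^{4/3}+\sqrt E)\bigr)\|u\|_{L^2(S)},\qquad u\in\operatorname{Ran}P_H(\lambda),\ \lambda\ge\kappa.\tag{4.1}$$
The second is Theorem 2.12 there. Let $\gamma\in(0,1)$, and suppose that
$$\|u\|^2\le d_0e^{d_1(\lambda-\kappa)^\gamma}\|u\|^2_{L^2(S)}$$
for all $\lambda>\kappa$ and all $u\in\operatorname{Ran}P_H(\lambda)$. Then for $0<t\le T$,
$$C_T^2\le\frac{C_\gamma}{t}(2d_0+1)^{C_\gamma}\exp\Bigl(C_\gamma(d_1t^{-\gamma})^{\frac1{1-\gamma}}+2\kappa_-t-2\kappa_+(T-t)\Bigr),\tag{4.2}$$
where $\kappa_\pm=\max\{\pm\kappa,0\}$ and $C_\gamma$ depends only on $\gamma$.

**Theorem 4.1** (Spectral inequalities in the plane). *Let $d=2$ and let $V\in L^\infty(\Omega)$ be real-valued. For all $\lambda\ge\kappa$ and all $u\in\operatorname{Ran}P_H(\lambda)$,*
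$$\text{(a)}\qquad\|u\|\le\exp\bigl(C(k\ln^2k+\sqrt{kE}\,\ln k)\bigr)\|u\|_{L^2(S)},$$
$$\text{(b)}\qquad\|u\|\le\exp\bigl(C(k^{6/5}+E^{3/5})\ln^{6/5}k\bigr)\|u\|_{L^2(S)}.$$

Up to logarithms, (a) has Landis' exponent for $E\le k$, and (b) improves (4.1) for $E\le k^2$.

*Proof.* After scaling and adding a constant to $V$, we may assume $G=1$ and $\kappa=0$, so that $E=\lambda$. We may also assume that $\lambda\ge1$ and that $u$ is real with $\|u\|=1$.

Inequality (4.1) implies both claims if $k<k_0$. It also implies (a) if $2\lambda>k^2$, and (b) if $\lambda>k^3$. We exclude these cases.

Let $u_j=(H/2\lambda)^ju$. Then $\|u_j\|\le2^{-j}$, and $u_j\in H^2\cap W^{2,4}_{\rm loc}$ by elliptic regularity. Put $U=(u_0,\dots,u_n)$ and
$$\Lambda(\xi_0,\dots,\xi_n)=2\lambda\,(\xi_1,\dots,\xi_n,0).$$
Then $\|\Lambda\|=2\lambda$ and $\|(H-\Lambda)U\|\le\lambda2^{-n}$.

For claim (a) we apply Theorem 2.3(a). For claim (b) we apply Theorem 2.3(b) with $\max\{k,\sqrt{2\lambda}\}$ in place of $k$. In both cases $\tau_*\ge\sqrt\lambda$ and $\ln\tau_*\le C\ln k$. Choosing $n=\lceil C\tau_*\rceil$ with $C$ large, we obtain
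$$\tfrac12\le e^{C\tau_*}\|U\|_{L^2(S')}.\tag{4.3}$$

It remains to bound $U$ on $S'$ in terms of $u$ on $S$. The function $\Phi(t)=\mathbf 1_{S'}\cos(t\sqrt H)u$ is entire and satisfies $\|\Phi(t)\|\le e^{\sqrt\lambda|t|}$. Solutions of the wave equation $\partial_t^2+H$ propagate with speed at most one, and $H\ge0$. Hence
$$\|\Phi(t)\|\le\|u\|_{L^2(S)}\qquad\text{for }t\in[-\delta/2,\delta/2].$$
We apply the two-constants theorem in the unit disc slit along this interval. It gives $\theta=\theta(\delta)>0$ such that
$$\|\Phi(t)\|\le e^{\sqrt\lambda}\|u\|_{L^2(S)}^\theta\qquad\text{for complex }|t|\le1/2 .$$
By Cauchy's estimates,
$$\|u_j\|_{L^2(S')}\le\|\Phi^{(2j)}(0)\|\le(2j)!\,4^je^{\sqrt\lambda}\|u\|_{L^2(S)}^\theta .$$
Together with (4.3) this yields $\|u\|_{L^2(S)}\ge e^{-C\tau_*\ln k}$, which is the claim in both cases. ∎

We now apply (4.2), with $\gamma=1/2$ in case (a) and $\gamma=3/5$ in case (b).

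**Theorem 4.2** (Control cost in the plane). *Let $d=2$ and let $V\in L^\infty(\Omega)$ be real-valued. For all $0<t\le T$,*
$$C_T^2\le\frac1t\exp\bigl(C\,\Gamma(t)+2\kappa_-t-2\kappa_+(T-t)\bigr),$$
*where*
$$\Gamma(t)=\min\Bigl\{k\ln^2k\,\Bigl(1+\frac{G^2}t\Bigr),\;\;(k\ln k)^{6/5}+\ln^3k\,\Bigl(\frac{G^2}t\Bigr)^{3/2}\Bigr\}.$$

We turn to lower bounds. In the next theorem, $k$ is a free parameter.

**Theorem 4.3.** *Let $G=1$ and $S=\bigcup_{j\in\mathbb Z^d}B(j,\delta)$. Put $p=1$ if $d\le2$ and $p=4/3$ if $d\ge3$. For every large $k$ there are a $\mathbb Z^d$-periodic potential with $0\le V\le2k^2$, a number $\lambda>0$, and a periodic function $u\ne0$ such that*
$$(-\Delta+V)u=\lambda u,\qquad\|u\|_{L^2(S\cap[0,1]^d)}\le e^{-ck^p}\|u\|_{L^2([0,1]^d)} .$$
*Here $\lambda\le C$ if $d\le2$, and $\lambda\le Ck^{6/5}$ if $d\ge3$. For every $\omega\in\mathbb R$, the control cost for the potential $V+\omega$ satisfies*
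$$C_T^2\ge e^{2ck^p}\Bigl(\int_0^Te^{2(\lambda+\omega)t}\,dt\Bigr)^{-1}.\tag{4.4}$$

The construction for $d\ge3$ repeatedly converts a decaying mode into a faster one, using only real functions.

**Lemma 4.4.** *There are absolute constants $\eta_0,C_0>0$ with the following property. Let $n,n'\in2\pi\mathbb N$ satisfy $0<D:=n'^2-n^2\le\eta_0n^2$, and let $\mu\ge n$. Then there is a smooth real function $u(x,y_1,y_2)$ on $[0,12\mu/D]\times(\mathbb R/\mathbb Z)^2$ such that:*

- *$u=e^{-\mu x}\cos(ny_1)$ near the left end;*
- *$u$ is a positive multiple of $e^{-\sqrt{\mu^2+D}\,x}\cos(n'y_2)$ near the right end, and $|u|\le1$ at that end;*
- *$|\Delta u-(\mu^2-n^2)u|\le C_0D|u|$ everywhere.*

*Proof.* Put $\eta=D/n^2$ and $\beta=D/(4\mu^2)\le\eta/4$. Introduce the variables
$$t=\frac{Dx}{2\mu}-3\in[-3,3],\qquad\theta_1=ny_1,\qquad\theta_2=n'y_2 .$$
For $u=e^{-\mu x}v(t,\theta_1,\theta_2)$ we have $\Delta u-(\mu^2-n^2)u=n^2e^{-\mu x}\mathcal Pv$, where
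$$\mathcal P=\partial_{\theta_1}^2+(1+\eta)\partial_{\theta_2}^2+1-\eta\partial_t+\eta\beta\partial_t^2 .$$
So we need a function $v$ with $|\mathcal Pv|\le C\eta|v|$.

*An approximate solution.* Let $\gamma_1,\gamma_2>0$ solve $\gamma_1+\beta\gamma_1^2=2+\eta$ and $\gamma_2+\beta\gamma_2^2=1$. Then $\mathcal P$ annihilates $e^{-\gamma_1t}\cos((1+\eta)\theta_1+\text{const})$ and $e^{-\gamma_2t}\cos\theta_2$. For small $\eta_0$ we have $\gamma_1\ge3/2$ and $1/2\le\gamma_2\le1$.

Fix three smooth functions:

- $\chi\colon\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$;
- $h$, non-decreasing, constant on $(-\infty,-5/2]$, with $h(t)=t$ for $t\ge-2$;
- $\varrho$, of period $\pi$, with $\varrho(\theta)=\theta$ for $|\theta|\le\pi/4$.

Define
$$v_0=a(t)\cos\Theta+b(t)\cos\theta_2,$$
where
$$a=\chi(t)e^{-\gamma_1h(t)},\qquad b=\chi(-t)e^{-\gamma_2t},\qquad\Theta=\theta_1+\eta\chi(-t)\varrho(\theta_1).$$
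Then $\mathcal Pv_0=\eta e_0$, and $v_0$ and $e_0$ are bounded in every $C^j$, uniformly in the parameters. The function $e_0$ vanishes near $t=\pm3$. It also vanishes on
$$\mathcal O=\{|t|<1,\ \operatorname{dist}(\theta_1,\pi\mathbb Z)<\pi/4\}.$$

*The zeros of $v_0$ are non-degenerate outside $\mathcal O$.* Put
$$q=(\partial_{\theta_1}v_0)^2+(1+\eta)(\partial_{\theta_2}v_0)^2+\eta\beta(\partial_tv_0)^2 .$$
For $|t|\ge1$ we have $|a-b|\ge c$. Since $1-|\cos|\le|\sin|$ and $\partial_{\theta_1}\Theta\ge1/2$,
$$|a-b|\le|v_0|+2|\partial_{\theta_1}v_0|+|\partial_{\theta_2}v_0| .$$
For $|t|\le1$ and $\operatorname{dist}(\theta_1,\pi\mathbb Z)\ge\pi/4$ we have $|\partial_{\theta_1}v_0|\ge c$. Hence $q+v_0^2\ge c$ outside $\mathcal O$.

*The correction.* Let $g=-e_0/(2(q+v_0^2))$ outside $\mathcal O$, and $g=0$ on $\mathcal O$. This function is smooth and uniformly bounded in $C^2$. Put $v=v_0+\eta gv_0^2$. Then $|v|\ge|v_0|/2$ for small $\eta_0$, and
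$$\mathcal Pv=\eta\bigl(e_0+2gq+O(|v_0|)\bigr)=\eta\bigl(-2gv_0^2+O(|v_0|)\bigr)=O(\eta|v|).$$

Near $t=-3$ we have $v=a(-3)\cos\theta_1$, with $a(-3)\ge1$. Near $t=3$ we have $v=e^{-\gamma_2t}\cos\theta_2$, and $(\mu+\gamma_2D/2\mu)^2=\mu^2+D$. Dividing by $a(-3)$ completes the proof. ∎

*Proof of Theorem 4.3.* Write $x=x_1-1/2$ and $w=1/2-\delta$. The slab $|x|\le w$ does not meet $S$. We construct $u$ for $x\in[0,1/2]$, with $\partial_xu=0$ at both ends, and extend it evenly and periodically.

Let $d\ge3$. The function $u$ will depend only on $x$, $y_1=x_2$ and $y_2=x_3$.

*The well.* Choose $n_0\in2\pi\mathbb N$ with $|n_0-k^{3/5}|\le2\pi$. Put $\lambda=2n_0^2$ and $\mu_0=\sqrt{n_0^2+k^2}$. Let $x_0\in(\frac\pi{4n_0},\frac\pi{2n_0})$ solve $n_0\tan(n_0x_0)=\mu_0$. On $[0,x_0]$ set
$$u=\cos(n_0x)\cos(n_0y_1),\qquad V=0 .$$
At $x_0$ this function joins a multiple of $e^{-\mu_0x}\cos(n_0y_1)$ in a $C^1$ manner.

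*The conversions.* Fix $\epsilon=\min\{\eta_0,1/(2C_0)\}$. Let $n_{j+1}$ be the largest element of $2\pi\mathbb N$ such that
$$D_j:=n_{j+1}^2-n_j^2\le\epsilon\min\{n_j^2,k^2\}.$$
As long as $n_j\le k^{4/3}$ and $k$ is large, we have $D_j\ge\frac\epsilon2\min\{n_j^2,k^2\}$. Starting at $x_0$, we apply Lemma 4.4 successively with $\mu_j=\sqrt{n_j^2+k^2}$, exchanging $y_1$ and $y_2$ each time. We stop at the first index $J$ with $n_J\ge c_1k^{4/3}$, where $c_1\in(0,1)$ is chosen below.

In the steps with $n_j\le k$, the numbers $n_j^2$ grow geometrically. These steps therefore have total length at most $Ck/n_0^2=O(k^{-1/5})$. There are at most $Cc_1^2k^{2/3}+1$ further steps, each of length at most $Cc_1k^{-2/3}$. Their total length is at most $Cc_1^3+o(1)$. We fix $c_1$ so small that all steps end before $x=w/2$.

*The tail.* Put $\mu=\mu_J\ge c_1k^{4/3}$. We continue with the last mode, but replace its factor $e^{-\mu x}$ by
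$$\gamma(x)=e^{-\mu x}+\tilde\chi(x)e^{-\mu(1-x)} .$$
Here $\tilde\chi$ is smooth with values in $[0,1]$, vanishes on $[0,w/2]$, and equals $1$ on $[w,1/2]$. Then $\gamma'(1/2)=0$ and $\gamma''/\gamma=\mu^2+O(\mu e^{-2\delta\mu})$.

For $x>x_0$ we have thus achieved $|\Delta u-k^2u|\le\frac12k^2|u|$. There we define $V=\lambda+\Delta u/u$ where $u\ne0$, and $V=k^2$ where $u=0$. Then $0\le V\le2k^2$ and $(-\Delta+V)u=\lambda u$. We have $|u|\le2e^{-\mu w/2}$ for $w\le x\le1/2$, while $\|u\|^2_{L^2([0,1]^d)}\ge c/n_0$. This gives the asserted smallness on $S$.

For $d\le2$ no conversions are needed. Take $\nu=\pi/w$ and $\lambda=\nu^2$. Let $u=\cos(\nu x)$ up to the point $x_0<w/2$ at which $\nu\tan(\nu x_0)=k$, and continue with a multiple of $\gamma$, using $\mu=k$.

On the torus, (4.4) follows by inserting $u$ into (1.1). On $\mathbb R^d$ we insert $u_R=\chi(\cdot/R)u$ with $0\ne\chi\in C_c^\infty(\mathbb R^d)$. Since $\|(H-\lambda)u_R\|=o(\|u_R\|)$, we have $e^{-tH}u_R=e^{-\lambda t}u_R+o(\|u_R\|)$ uniformly on $[0,T]$. Letting $R\to\infty$ gives (4.4). ∎

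*Proof of Theorem 1.1.* For the upper bound in part 1, use the first expression for $\Gamma$ in Theorem 4.2 with $t=T$, noting that $\kappa_-=0$. For part 2, use the second expression with $t=M^{-2/5}\ln^{6/5}M$, noting that $\kappa_-\le M$. The upper bound in part 3 follows from (4.1) and (4.2) with $\gamma=1/2$ and $t=M^{-1/2}$.

For the lower bounds, scale to $G=1$ and use (4.4) with $\omega=0$ and $2k^2=M$. Since $\lambda=o(k^p)$, this gives $\ln C_T\ge ck^p$ for fixed $T$. ∎

## 5 De-homogenization

In the de-homogenization regime of [NTTV, Section 5], one takes $\Omega=\mathbb R^d$ and lets $G\to\infty$ with $\delta/G$ fixed. We normalize $\|V\|_\infty\le1$, so that the parameter $k$ of Theorem 4.2 is at most $CG$.

For $\kappa>0$, it is shown in [NTTV] that a time $T\sim G^{4/3}$ keeps the cost bounded. For $\kappa<0$, that paper asks whether, and how fast, $C_\infty=\inf_TC_T$ grows with $G$. The following examples address both points in the worst case over potentials.

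**Example 5.1** (The plane). Let $d=2$, and apply Theorem 4.2 with $t=(G\ln G)^{6/5}$. For every real $V$ with $\|V\|_\infty\le1$ and all large $G$,
$$\ln C_\infty\le C(G\ln G)^{6/5}.$$
If $\kappa>0$, the same choice shows that $C_T\le1$ as soon as $T\ge C\kappa^{-1}(G\ln G)^{6/5}$. In the plane, the time scale $G^{4/3}$ is therefore never needed.

**Example 5.2** (Lower bounds). Take $V$ from Theorem 4.3 with $k=G/2$, and put $V_G=G^{-2}V(\cdot/G)$. Then $0\le V_G\le1/2$, and the rescaled eigenvalue tends to zero as $G\to\infty$.

For the potential $V_G-1/2$ we have $\kappa<0$ when $G$ is large. The rescaled form of (4.4) gives
$$\ln C_\infty\ge cG^p .$$
For $d\ge3$ this matches the upper bound $\ln C_\infty\le CG^{4/3}$, which follows from (4.1) and (4.2) with $t=G$. The worst-case growth of $\ln C_\infty$ is thus exactly of order $G^{4/3}$ for $d\ge3$. For $d=2$ it lies between $G$ and $(G\ln G)^{6/5}$.

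For the potential $V_G+1/2$ we have $\kappa\ge1/2$, and (4.4) gives
$$C_T^2\ge\exp(cG^p-2T).$$
Hence for $d\ge3$ the time scale $G^{4/3}$ cannot be shortened, even for positive potentials.

## References

- [BK] J. Bourgain, C. E. Kenig, On localization in the continuous Anderson–Bernoulli model in higher dimension, *Invent. Math.* 161 (2005).
- [DZZ] T. Duyckaerts, X. Zhang, E. Zuazua, On the optimality of the observability inequalities for parabolic and hyperbolic systems with potentials, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 25 (2008).
- [EL] S. Ervedoza, K. Le Balc'h, Cost of observability inequalities for elliptic equations in 2-d with potentials and applications to control theory, *Comm. Partial Differential Equations* 48 (2023).
- [FK] N. D. Filonov, S. T. Krymskii, On the speed of decreasing of solutions to the Schrödinger equation on a half-cylinder, preprint (2023).
- [FZ] E. Fernández-Cara, E. Zuazua, The cost of approximate controllability for heat equations: the linear case, *Adv. Differential Equations* 5 (2000).
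- [KSW] C. Kenig, L. Silvestre, J.-N. Wang, On Landis' conjecture in the plane, *Comm. Partial Differential Equations* 40 (2015).
- [LMNN] A. Logunov, E. Malinnikova, N. Nadirashvili, F. Nazarov, The Landis conjecture on exponential decay, arXiv:2007.07034.
- [LS] K. Le Balc'h, D. A. Souza, Quantitative unique continuation for real-valued solutions to second order elliptic equations in the plane, arXiv:2401.00441.
- [LT] K. Le Balc'h, L. Thabouti, Elliptic $L^p$ Carleman estimates near the boundary, quantitative unique continuation, and applications to controllability and stabilization, arXiv:2611.11410.
- [Me] V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, *Mat. Sb.* 182 (1991).
- [NTTV] I. Nakić, M. Täufer, M. Tautenhahn, I. Veselić, Sharp estimates and homogenization of the control cost of the heat equation on large domains, *ESAIM Control Optim. Calc. Var.* 26 (2020).
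- [Pl] A. Pliś, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, *Bull. Acad. Polon. Sci.* 11 (1963).
- [Si] B. Simon, Schrödinger semigroups, *Bull. Amer. Math. Soc.* 7 (1982).
- [Ve] I. N. Vekua, *Generalized Analytic Functions*, Pergamon Press, 1962.
- [WZ] M. Wang, C. Zhang, Observability from measurable sets for heat equations with bounded space-time potentials, arXiv:2611.16811.
- [ZZ] J. Zhu, J. Zhuge, The observability inequalities for heat equations with potentials, *ESAIM Control Optim. Calc. Var.* (2025).
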